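\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\labelenumi}{\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Val}{Val}

\title{On Fatou sets of projective varieties\\ over non-archimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
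 We show that every automorphism of a projective variety over a complete discretely valued field
 of characteristic zero has a non-empty Fatou set over the completed algebraic closure.
 The same holds for a surjective endomorphism which is polarized, acts on a rationally connected
 variety, or has degree invertible in the residue field. No hypothesis is made on the reduction.
 For smooth varieties over a $p$-adic field, we deduce that an iterate maps some polydisc into itself.
\end{abstract}

\section{Introduction}
The Fatou set of an endomorphism $f$ of a projective variety $X$ is the largest open set on which
the iterates of $f$ are equicontinuous. Its non-archimedean version in higher dimension was
introduced by Kawaguchi and Silverman \cite{KS}. Throughout this paper, $X$ and $f$ are defined over
a complete discretely valued field $K$ of characteristic $0$ with perfect residue field $k$.
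The Fatou set is a subset of $X(C)$, where $C$ is the completion of an algebraic closure of $K$.
The case to keep in mind is $C=\mathbb{C}_p$.

One motivation comes from arithmetic dynamics. A map over a number field has good reduction at
almost all places, and at such a place an iterate preserves a residue disc. This allows one to study
orbits by $p$-adic analysis (cf.\ \cite{Amerik}, \cite{BGT}). At a place of bad reduction the map
may expand distances, and it is not clear that any region of stable behavior survives. Over the
complex numbers there may be none, as is shown by Latt\`es maps and by hyperbolic automorphisms of
abelian surfaces and their Kummer quotients.

We therefore ask whether the non-archimedean Fatou set is always non-empty. For $\PP^1$ this was
proved by Benedetto \cite{Benedetto}, who found a non-repelling fixed point by the holomorphic index
formula. In higher dimension that formula does not exclude a fixed point with one multiplier close
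to $1$ and another one large, and the question is recorded as open in \cite{RV} already for
projective spaces. Our aim is to treat arbitrary projective varieties, and in particular to settle
the question for automorphisms.

\begin{thm}[Theorem \ref{thm:main}, Proposition \ref{prop:examples}]\label{thm:intro}
 Let $X$ be a projective variety over $K$, possibly singular, and $f$ a surjective endomorphism
 of $X$. The Fatou set of $f$ is non-empty in each of the following cases:
 \begin{enumerate}
  \item $f$ is an automorphism.
  \item $X$ is rationally connected.
  \item $f$ is polarized.
  \item The degree of $f$ is invertible in $k$.
 \end{enumerate}
\end{thm}

If $k$ has characteristic $0$, the case iv) covers all surjective endomorphisms.
This case relies on the recent non-vanishing theorem for the canonical bundle (\cite{OpenAI}; see
also \cite{NV}). The cases i), ii) and iii) do not.

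A Fatou set might consist of wandering pieces only. Our proof gives a region which is closed as well
as invariant, and this leads to a stronger conclusion over $p$-adic fields.

\begin{thm}[Theorem \ref{thm:polydisc}]\label{thm:intro-polydisc}
 In the situation of Theorem \ref{thm:intro}, assume that $K$ is a finite extension of $\Q_p$ and
 that $X$ is smooth. Then an iterate of $f$ maps some polydisc in $X$, defined over a finite
 extension of $K$, into itself.
\end{thm}

Thus an automorphism of a smooth projective variety over a number field has a periodic polydisc at
every finite place, including those of bad reduction.

The four cases in Theorem \ref{thm:intro} enter only through the self-map $g$ induced on the base of
the maximal rationally connected fibration. We do not know whether the conclusion holds for a
non-polarized $f$ when the residue characteristic divides $\deg g$. Nor do we treat fields of positive
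characteristic, or maps which are not defined over a discretely valued subfield of $C$.

The idea of the proof is easiest to see when $f$ fixes a divisorial valuation of $K(X)$.
Then $f$ induces a dominant rational self-map on a component of the special fiber of some model.
By an argument of Fakhruddin \cite{Fakhruddin} and Amerik \cite{Amerik}, based on Hrushovski's theorem
\cite{Hrushovski}, some closed point of this component never falls into the indeterminacy locus,
and its residue class lies in the Fatou set. On a non-uniruled variety we find such a valuation by
adapting N\'eron's minimal components (\cite[\S 4.3]{BLR}; cf.\ \cite{KoSo}, \cite{MN}).
In general there is none; the map $z\mapsto pz$ on $\PP^1$ is an example.
We then take a fixed valuation on the base of the maximal rationally connected fibration, and apply
the Lefschetz fixed point theorem to finer and finer skeleta of the fiber. This gives valuations $v$
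such that $v(f^*h)\ge v(h)$ for all $h$ in an affine coordinate ring. Fixed points on trees of
valuations have been used in a similar spirit by Rivera-Letelier \cite{RL}, Favre--Jonsson \cite{FJ}
and Birkett \cite{Birkett}, and we follow Berkovich \cite{Berkovich} in using Galois alterations
to obtain skeleta. The remaining difficulty is that $f^*h$ has a denominator, which may vanish on the
region defined by $v$. We control it by passing to a limit of the valuations $v$ and using
Abhyankar's inequality, which reduces the problem to a rational map over $k$.

Section \ref{sec:Fatou} introduces the condition under which we work, and verifies it in the four
cases above. The main theorem is proved in Section \ref{sec:proof}. Section \ref{sec:applications}
contains its consequences, among them Theorem \ref{thm:intro-polydisc}.

\medbreak
\noindent{\bfseries Notation}\quad
We write $\OO$ for the ring of integers of $K$ and $\varpi$ for a uniformizer.
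By enlarging $K$ we mean replacing it with a finite extension of the completion of its maximal
unramified extension. This makes $k$ algebraically closed and does not change $C$.
Varieties are geometrically integral.

Valuations are written additively. Unless otherwise stated, they are real-valued and extend
the valuation of $K$, normalized so that $\varpi$ has value $1$.
A valuation $v$ of a finitely generated extension $F/K$ is divisorial if it is discrete and its
residue field $\kappa(v)$ has the same transcendence degree over $k$ as $F$ has over $K$.
Its ring $\OO_v$ is then a localization of a normal finitely generated $\OO$-algebra.
For a dominant map $f$, we put $f_*v=v\circ f^*$.
The Berkovich analytification is denoted by $(-)^{\an}$.

\section{Fatou sets}\label{sec:Fatou}
\subsection{Statement of the main theorem}
Let $X\subset\PP^n_K$ be a projective variety of dimension $N\ge 1$ with function field $F$, and $f$
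a surjective endomorphism of $X$. For $0\le j\le n$, we put
\[
 U_j=\{(x_0:\cdots:x_n)\in X(C)\mid |x_j|=\max\nolimits_i|x_i|\}.
\]
We endow $X(C)$ with the chordal metric (cf.\ \cite[\S 1]{KS}). On $U_j$ it is the distance given by
the maximum norm in the coordinates $x_i/x_j$. The Fatou set of $f$ is the largest open subset of
$X(C)$ at each point of which $\{f^m\}_{m\ge 0}$ is equicontinuous.
Since morphisms of projective varieties are Lipschitz, it does not depend on the embedding and is
unchanged when $f$ is replaced by an iterate.

By a polydisc in $X$ we mean an analytic domain in the smooth locus of $X_C^{\an}$ which is isomorphic
to the closed unit polydisc of dimension $N$. We identify it with its set of $C$-valued points,
which is open in $X(C)$.

A projective variety $W$ over a field of characteristic $0$ is rationally connected if there are an
integral scheme $M$ of finite type and a morphism $e\colon M\times\PP^1\to W$ such that
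$(e(\cdot,0),e(\cdot,\infty))\colon M\to W\times W$ is dominant (cf.\ \cite[IV.3]{Kollar}).
This property is birationally invariant and stable under extension of the base field.

\begin{defn}\label{defn:admissible}
 We call $f$ admissible if, after enlarging $K$ and replacing $f$ by an iterate, there are
 \begin{itemize}
  \item a field $K\subset F_0\subset F$ with $f^*F_0\subset F_0$, such that $F$ is the function field of
        a rationally connected projective variety over $F_0$,
  \item and a divisorial valuation $y$ of $F_0$ such that $y\circ f^*=y$.
 \end{itemize}
 The cases $F_0=K$ and $F_0=F$ are allowed.
\end{defn}

\begin{thm}\label{thm:main}
 If $f$ is admissible, there are a polydisc $D$ in $X$, an integer $\ell\ge 1$ and an index $j$ such
 that $f^{\ell m}(D)\subset U_j$ for every $m\ge 0$. In particular, $D$ is contained in the Fatou set.
\end{thm}

The second assertion follows from the first, since a power series bounded by $1$ on the unit polydisc
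is $1$-Lipschitz.

\subsection{Examples: admissible endomorphisms}
Recall that $f$ is polarized if $f^*\mathcal{L}\cong\mathcal{L}^{\otimes q}$ for an ample line bundle
$\mathcal{L}$ and an integer $q\ge 2$.

\begin{prop}\label{prop:examples}
 The endomorphism $f$ is admissible in each of the four cases of Theorem \ref{thm:intro}.
\end{prop}

We need to find periodic divisorial valuations on non-uniruled varieties.
Assume that $k$ is algebraically closed, and let $Y$ be a smooth projective variety over $K$ of
dimension $d\ge 1$ with $Y(K)\neq\varnothing$.
Let $\mathcal{P}$ be the set of surjective valuations $y\colon K(Y)^\times\to\Z$ such that $\OO_y$ is
a localization of a smooth $\OO$-algebra; here we allow $y$ to be trivial on $K$.
We call $y\in\mathcal{P}$ vertical if $y(\varpi)>0$. As $k$ is perfect, the vertical elements are exactly
the divisorial valuations with value group $\Z$.
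For $y\in\mathcal{P}$, the module $\Omega^d_{\OO_y/\OO}$ is free of rank one. It defines the order
$\ord_y(s)$ of a rational pluricanonical form $s$.

Take a projective flat $\OO$-model $\overline{\Y}$ of $Y$. The smoothening process gives a weak N\'eron
model $\Y\to\overline{\Y}$. It is a smooth separated $\OO$-scheme of finite type with generic fiber $Y$,
on which every $y\in\mathcal{P}$ has a center (\cite[\S 3.1, Theorem 3 and \S 3.5, Proposition 4]{BLR}).
The components of its special fiber give a non-empty finite subset $\mathcal{C}\subset\mathcal{P}$.

\begin{lem}\label{lem:Neron}
 Let $y\in\mathcal{P}\setminus\mathcal{C}$ be vertical, and $\omega$ a generator of $\Omega^d_{\Y/\OO}$
 at the center $z$ of $y$. Then $\ord_y(\omega)\ge 1$.
\end{lem}

\begin{proof}
 The map $\Omega^1_{\Y/\OO}\otimes\kappa(y)\to\Omega^1_{\OO_y/\OO}\otimes\kappa(y)=\Omega^1_{\kappa(y)/k}$
 factors through $\Omega^1_{\kappa(z)/k}\otimes\kappa(y)$. This space has dimension less than $d$,
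 because $z$ is not a generic point of the special fiber.
\end{proof}

\begin{lem}\label{lem:birational}
 If $Y$ is not uniruled, there is a non-empty finite set of divisorial valuations of $K(Y)$ which is
 preserved by every birational self-map of $Y$.
\end{lem}

\begin{proof}
 Consider sequences $(s_m)$, indexed by an infinite set of positive integers, in which $s_m$ is a
 non-zero rational $m$-canonical form. We call such a sequence moderate if there is a non-empty finite
 set $S\subset K(Y)^\times$ with
 \[
  \ord_y(s_m)\ge\min_{h\in S}y(h)\qquad\text{for all $y\in\mathcal{P}$ and all $m$.}
 \]
 Let $\mathcal{M}$ be the set of vertical $y\in\mathcal{P}$ such that $\ord_y(s_m)$ is bounded for some
 moderate sequence. It is defined in terms of $K(Y)/K$ alone, so birational self-maps preserve it.

 We claim that $\mathcal{M}\subset\mathcal{C}$. Let $y$, $z$, $\omega$ be as in Lemma \ref{lem:Neron}, and
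 write a moderate sequence as $s_m=a_m\omega^{\otimes m}$. Take a non-zero $b\in\OO_{\Y,z}$ with
 $bS\subset\OO_{\Y,z}$. Then $ba_m$ has no pole along any prime divisor of $\Y$ through $z$, and hence
 lies in $\OO_{\Y,z}$. Therefore $\ord_y(s_m)\ge m-y(b)$, and $y\notin\mathcal{M}$.

 It remains to see that $\mathcal{M}\neq\varnothing$. The canonical bundle $\omega_Y$ is pseudo-effective
 by \cite[Corollary 0.3]{BDPP}. Hence there is a very ample line bundle $\mathcal{A}$ such that
 $\omega_Y^{\otimes m}\otimes\mathcal{A}$ has a non-zero section $t_m$ for every $m\ge 1$
 (\cite[Corollary V.1.4]{Nakayama}). Let $b_0,\ldots,b_r$ be a basis of $H^0(Y,\mathcal{A})$.
 We take as $\overline{\Y}$ the closure of $Y$ in $\PP^r_\OO$, and extend $\mathcal{A}$ to $\Y$ by
 pulling back $\OO(1)$. Multiplying $t_m$ by a power of $\varpi$, we may assume that it is regular on
 $\Y$ and does not vanish on the whole special fiber. Put $s_m=t_m/b_0$.
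 Then $\ord_y(s_m)\ge\min_i y(b_i/b_0)$ for every $y\in\mathcal{P}$, and for each $m$ equality holds for
 some $y\in\mathcal{C}$. An element of $\mathcal{C}$ which occurs for infinitely many $m$ lies
 in $\mathcal{M}$.
\end{proof}

\begin{lem}\label{lem:tame}
 Assume that $V=H^0(Y,\omega_Y^{\otimes m})$ is non-zero for some $m\ge 1$. Let $g$ be a dominant
 rational self-map of $Y$ whose degree is invertible in $k$. After enlarging $K$, the map $g$ has a
 periodic divisorial valuation.
\end{lem}

\begin{proof}
 The map $g^*$ is an automorphism of $V$, and we may assume that its eigenvalues lie in $K$.
 If $y\in\mathcal{P}$ is vertical, so is $g_*y$, and
 \begin{equation}\label{eq:ord}
  \ord_y(g^*s)\ge\ord_{g_*y}(s).
 \end{equation}
 Let $\Lambda\subset V$ be the lattice of forms which are regular on $\Y$. It consists of the forms $s$
 with $\ord_y(s)\ge 0$ for all vertical $y$, so $g^*\Lambda\subset\Lambda$.

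 We show that $g^*\Lambda=\Lambda$. It suffices to prove that every eigenvalue $c\in\OO$ is a unit.
 Let $s$ be an eigenvector. Choose $a$ such that $\varpi^as$ comes from a global section of
 $(\Omega^d_{\overline{\Y}/\OO})^{\otimes m}$. For a finite extension $K'/K$, we measure orders on $Y_{K'}$
 with the normalization in which $\varpi$ has order $1$. Since $\overline{\Y}$ is proper, $s$ has order at
 least $-a$ at every vertical valuation of $Y_{K'}$, whatever $K'$ is.

 Fix $y_0\in\mathcal{C}$ and $i\ge 1$. The local degrees of $g^i$ at the valuations $y$ with $g^i_*y=y_0$
 add up to $(\deg g)^i$. Hence one of them is invertible in $k$, and the corresponding $y$ is tamely
 ramified over $y_0$, say with index $e$. Put $K'=K(\varpi^{1/e})$ and extend $y$ to a valuation $y'$
 of $K'(Y)$. By Abhyankar's lemma, $y'$ is unramified over the unique extension of $y_0$, whose ring is
 $\OO_{y_0}\otimes_\OO\OO_{K'}$. Thus $y'$ is a vertical valuation of $Y_{K'}$, and
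 \[
  \ord_{y_0}(s)=\ord_{y'}(g^{i*}s)=i\,y_0(c)+\ord_{y'}(s)\ge i\,y_0(c)-a.
 \]
 As $i$ is arbitrary, $c$ is a unit.

 Now let $\mathcal{M}$ be the set of vertical $y$ such that $\ord_y(s)=0$ for some $s\in\Lambda$.
 It is non-empty, and is contained in $\mathcal{C}$ by Lemma \ref{lem:Neron}. For such $y$ and $s$, write
 $s=g^*s'$ with $s'\in\Lambda$. Then \eqref{eq:ord} gives $\ord_{g_*y}(s')=0$.
 Hence $g_*$ maps the finite set $\mathcal{M}$ into itself.
\end{proof}

\begin{lem}\label{lem:abelian}
 Let $g$ be a surjective self-morphism of an abelian variety $A$ over $K$. After enlarging $K$, the
 map $g$ has a periodic divisorial valuation.
\end{lem}

\begin{proof}
 We may assume that $A$ has semi-abelian reduction. The map $g$ is an isogeny followed by a translation,
 and it extends to the N\'eron model. The isogeny induces an isogeny on the identity component of the
 special fiber (\cite[\S 7.3, Proposition 6]{BLR}). Hence $g$ maps the finite set of generic points of
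 the special fiber into itself.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:examples}]
 We enlarge $K$ freely. Let $X\dashrightarrow Y$ be the maximal rationally connected fibration of a
 resolution of $X$, with $Y$ smooth and projective, and put $F_0=K(Y)$. Its generic fiber is rationally
 connected, $Y$ is not uniruled (\cite[Corollary 1.4]{GHS}), and $f$ induces a dominant rational self-map
 $g$ of $Y$ (\cite[Theorem IV.5.5]{Kollar}). As $F/F_0$ is a regular extension, $\deg g$ divides $\deg f$.
 It suffices to find a periodic divisorial valuation for $g$.

 If $Y$ is a point, as in the case ii), we take the valuation of $K$. Assume that $\dim Y\ge 1$.
 In the case i), $g$ is birational and Lemma \ref{lem:birational} applies.
 In the case iii), we apply \cite[Proposition 1.6]{MZ} to the normalization of $X$. It says that a
 birational model of $Y$ has a finite cover by an abelian variety $A$, and that $g$ lifts to a surjective
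 self-morphism of $A$. We restrict to $F_0$ the valuation given by Lemma \ref{lem:abelian}.
 In the case iv), we use the non-vanishing theorem (\cite{OpenAI}, \cite{NV}): a smooth projective variety
 of characteristic $0$ with pseudo-effective canonical bundle has a non-zero pluricanonical form.
 By \cite[Corollary 0.3]{BDPP} it applies to $Y$, and we conclude by Lemma \ref{lem:tame}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
\subsection{First reduction}
We enlarge $K$ and replace $f$ by an iterate, so that $k$ is algebraically closed and we have $F_0$
and $y$ as in Definition \ref{defn:admissible}. Let $\mathcal{X}$ be the closure of $X$ in $\PP^n_\OO$.
We write $\Spec A_j$ for its non-empty standard affine charts, and put $B_j=A_j[1/\varpi]$.

A point $x\in X^{\an}$ consists of a point of the scheme $X$ and a valuation of its residue field.
For a function $h$ which is regular at $x$, we denote by $x(h)\in\R\cup\{\infty\}$ the valuation of its
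value. We use the same notation for $x\in X(C)$.

\begin{defn}
 Let $v$ be a valuation of $F$, and $R\subset F$ a localization of some $B_j$. We say that $x$ is
 dominated by $v$ on $R$ if every $h\in R$ is regular at $x$ and satisfies $x(h)\ge v(h)$.
\end{defn}

In this situation the following facts are immediate.
\begin{itemize}
 \item We have $x(h)=v(h)$ for every unit $h$ of $R$. Conversely, if a non-zero $h\in R$ satisfies
       $x(h)=v(h)$, then $x$ is dominated by $v$ on $R[1/h]$.
 \item Let $\theta$ be a tuple in $R\cap\OO_v$. Then its residue $\overline{\theta}(x)$ at $x$ satisfies
       every polynomial equation over $k$ which is satisfied by its residue $\overline{\theta}(v)$ at $v$.
\end{itemize}

\begin{lem}\label{lem:open}
 Let $v$ be divisorial, and $x\in X(C)$ a smooth point which is dominated by $v$ on $R$.
 Then all points of some polydisc containing $x$ are dominated by $v$ on $R$.
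\end{lem}

\begin{proof}
 First, for each $K$-derivation $\delta$ of $F$, the number $v(\delta h/h)$ is bounded below for
 $h\in F^\times$. Indeed, $\varpi^a\delta$ preserves $\OO_v$ for some $a$, because $\OO_v$ is essentially of
 finite type over $\OO$. If $e$ is the ramification index of $v$, then $h^e=\varpi^bu$ with
 $u\in\OO_v^\times$, and $e\,\delta h/h=\delta u/u$.

 Choose $K$-derivations $\delta_1,\ldots,\delta_N$ of $B_j$ which give a basis of the tangent space at $x$.
 They preserve $R$, and we have a ring homomorphism
 \[
  R\longrightarrow C[[s_1,\ldots,s_N]];\qquad
  h\longmapsto\sum_{i_1,\ldots,i_N\ge 0}(\delta_1^{i_1}\cdots\delta_N^{i_N}h)(x)\,
  \frac{s_1^{i_1}\cdots s_N^{i_N}}{i_1!\cdots i_N!}.
 \]
 The valuation of $i!$ grows at most linearly. Hence there is a constant $c$, independent of $h$, such that
 the coefficients of total degree $i$ have valuation at least $v(h)-ci$. On the polydisc where all
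 $s_l$ have valuation at least $c+1$, the series converges and its values have valuation at least $v(h)$.
 This gives an analytic map to $X$ whose image consists of points dominated by $v$ on $R$.
 It sends $0$ to $x$ and is \'etale at $0$, so it is an embedding on a smaller polydisc.
\end{proof}

Theorem \ref{thm:main} will be deduced from this lemma and the following proposition.

\begin{prop}\label{prop:key}
 There are an index $j$, a localization $R\subset F$ of $B_j$ and a divisorial valuation $v$ of $F$ with
 the following properties:
 \begin{enumerate}
  \item $v\ge 0$ on $A_j$.
  \item $f^*R\subset R$, and $v(f^*h)\ge v(h)$ for every $h\in R$.
  \item Some smooth point of $X(C)$ is dominated by $v$ on $R$.
 \end{enumerate}
\end{prop}

\subsection{Skeleta of rationally connected varieties}
Let $L$ be the completion of $F_0$ at $y$, and $E$ the fraction field of the domain $F\otimes_{F_0}L$.
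It is the function field of a rationally connected variety over $L$. For a finite extension $E'/E$,
we write $\Val(E')$ for the space of valuations of $E'$ extending that of $L$, with the topology of
pointwise convergence.

A model of $E'$ is an integral projective flat $\OO_L$-scheme with function field $E'$.
It is called snc if it is regular and the support of its special fiber is a strict normal crossings
divisor. By de Jong's theorem \cite[Theorem 5.13, Corollary 5.15]{deJong}, for every model $\W_0$ of $E$
there are a finite Galois extension $E'/E$ with group $G$ and an snc model $\W$ of $E'$ which carries an
action of $G$ and dominates $\W_0$.

We recall some facts from \cite[\S 2.4, \S 3.1]{MN}. Let $u\in\Val(E')$ have center $z$ on $\W$.
Let $t_1,\ldots,t_r$ be local equations of the components of the special fiber through $z$, and $\eta$ the
generic point of the component of their intersection which contains $z$. We call $\eta$ the stratum of $z$.
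Let $\rho(u)$ be the monomial valuation at $\eta$ with weights $u(t_1),\ldots,u(t_r)$. Then
\begin{equation}\label{eq:retraction}
 u(h)\ge\rho(u)(h)\ge 0\qquad\text{for every $h\in\OO_{\W,z}$.}
\end{equation}
The monomial valuations form a compact polyhedron $\Sk(\W)\subset\Val(E')$, homeomorphic to the dual complex
of the special fiber, and $\rho$ extends to a continuous retraction $\W_L^{\an}\to\Sk(\W)$.
A monomial valuation with rational weights is divisorial over $L$.
A valuation with center $\eta$ is monomial if and only if the initial forms of $t_1,\ldots,t_r$ in its
graded ring are algebraically independent over $\kappa(\eta)$.

Put $W=\W_L/G$ and $\Delta=\Sk(\W)/G$. Then $W$ is a rationally connected projective variety with function
field $E$, and $\Delta\subset\Val(E)$ is a compact polyhedron. Since $W^{\an}=\W_L^{\an}/G$, we obtain a
continuous retraction $\overline{\rho}\colon W^{\an}\to\Delta$.

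The next lemma is a topological form of the argument of Bloch and Srinivas \cite{BS}.
In residue characteristic $0$, the analytification of a smooth projective rationally connected variety is
even contractible (cf.\ \cite{BF}).

\begin{lem}\label{lem:acyclic}
 The reduced rational cohomology of $\Delta$ vanishes.
\end{lem}

\begin{proof}
 Take $M$ and $e$ as in the definition of rational connectedness. For a general closed point $w_0\in W$,
 the image of $M\to W\times W$ contains the generic point of $\{w_0\}\times W$. A closed point of the fiber
 over it gives a finite extension $E_1/E$ and a morphism $e_1\colon\PP^1_{E_1}\to W$ which sends $0$ to $w_0$
 and restricts to the natural map $\Spec E_1\to\Spec E\to W$ at $\infty$. We may assume that $E_1/E$ is Galois.

 Let $\Delta_1\subset\Val(E_1)$ be the inverse image of $\Delta$. It is compact, being the inverse image of
 $\Delta$ in the analytification of the normalization of $W$ in $E_1$. Its quotient by the Galois group is
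 $\Delta$. Hence $H^*(\Delta,\Q)\to H^*(\Delta_1,\Q)$ is injective on \v{C}ech cohomology
 (\cite[Theorem III.7.2]{Bredon}).

 For $u\in\Delta_1$ and $t\in[0,\infty]$, consider the Gauss point of radius $t$ around $0$ on the projective
 line over the valued field $(E_1,u)$. Its image under $\overline{\rho}\circ e_1$ depends continuously on $(u,t)$.
 For $t=\infty$ we get the projection $\Delta_1\to\Delta$. For $t=0$ we get a constant map, since only one
 point of $W^{\an}$ lies over $w_0$. Thus the projection is null-homotopic, and the lemma follows.
\end{proof}

\subsection{Almost invariant valuations}
Since $y\circ f^*=y$, the restriction of $f^*$ to $F_0$ extends to an isometric endomorphism $\sigma$ of $L$.
The field $F_0\cdot\sigma(L)$ is finite over $\sigma(L)$, hence complete, and so equals $L$.
Therefore $E$ is finite over $f^*(F)\cdot\sigma(L)$. By comparing transcendence degrees, we see that the
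endomorphism $f^*\otimes\sigma$ of $F\otimes_{F_0}L$ is injective. It extends to an endomorphism of $E$, again
denoted by $f^*$, and gives a continuous self-map $f_*$ of $\Val(E)$.

\begin{lem}\label{lem:fixed}
 Let $E'$ and $\W$ be as in the previous subsection. There are $v'\in\Sk(\W)$ with rational weights and
 $u'\in\Val(E')$ such that $\rho(u')=v'$ and $u'|_E=f_*(v'|_E)$.
\end{lem}

\begin{proof}
 By Lemma \ref{lem:acyclic} and the Lefschetz fixed point theorem, the self-map $\overline{\rho}\circ f_*$ of
 $\Delta$ has a fixed point. Lifting it to $E'$, we find $v'$ and $u'$ with all the required properties except
 rationality. Let $\eta$ be the center of $v'$. It is the stratum of the center $z$ of $u'$.
 Let $t_1,\ldots,t_r$ be local equations at $z$ as before.

 Extend $v'$ to a valuation $v''$ of an algebraic closure $\overline{E}$ of $E'$, and extend $f^*$ to an
 embedding $\varphi\colon E'\to\overline{E}$. Composing $\varphi$ with an element of $G$, we may assume that
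 $v''\circ\varphi=u'$. Apply de Jong's theorem to the closure of the image of $\Spec\overline{E}$ in
 $\W\times_{\OO_L}(\W\otimes_{\OO_L,\sigma}\OO_L)$. We obtain an snc model $\W''$ of a finite extension
 $E''\subset\overline{E}$ of $E'$, with morphisms $q_1,q_2\colon\W''\to\W$ which induce the inclusion and
 $\varphi$, respectively. Let $z''$ be the center of $v''$ on $\W''$, $\eta''$ its stratum, and $w_0$ the
 retraction of $v''|_{E''}$ to $\Sk(\W'')$.

 The functions $t_i$ and $\varphi(t_i)$ are non-units of $\OO_{\W'',z''}$ dividing a power of $\varpi$.
 Thus each is a unit times a non-trivial monomial in the local equations of the special fiber.
 It follows that $q_1(\eta'')=\eta$, and that $q_2(\eta'')$ is a generization of $z$ with stratum $\eta$.
 The valuation $w_0|_{E'}$ has center $\eta$ and takes the same values on the $t_i$ as $v'$.
 Applying \eqref{eq:retraction} to $\W''$ and to $\W$, we get $v'\ge w_0\ge v'$ on $\OO_{\W,\eta}$.
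 Hence $w_0|_{E'}=v'$ is monomial.

 Now let $w\in\Sk(\W'')$ be any monomial valuation with center $\eta''$. The graded ring of $\OO_{\W'',\eta''}$
 with respect to $w$ is a polynomial ring over $\kappa(\eta'')$, in which the initial forms of the $t_i$ do
 not depend on the weights. They are algebraically independent over $\kappa(\eta)$ for $w=w_0$, and so
 $w|_{E'}$ is monomial for every $w$. Moreover, $\rho(w\circ\varphi)=w|_{E'}$ holds as soon as
 \[
  w(\varphi(t_i))=w(t_i)\qquad(1\le i\le r).
 \]
 Together with $w(\varpi)=1$, these are linear equations with integer coefficients in the weights of $w$.
 They have a positive real solution, given by $w_0$, and hence a positive rational solution $w$.
 We replace $v'$ and $u'$ by $w|_{E'}$ and $w\circ\varphi$.
\end{proof}

\begin{prop}\label{prop:almost}
 For every finite set $S\subset F^\times$ and every integer $c\ge 1$, there are a divisorial valuation $v$
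 of $F$ and an index $j$ such that
 \begin{enumerate}
  \item $v(f^*h)\ge v(h)\ge 0$ for every $h\in A_j$,
  \item and $\min\{v(f^*h),c\}=\min\{v(h),c\}$ for every $h\in S\cap A_j$.
 \end{enumerate}
\end{prop}

\begin{proof}
 Choose a model $\W_0$ of $E$ on which the natural rational map to $\mathcal{X}$, and the rational maps
 $(h:\varpi^c)$ to $\PP^1$ for $h\in S$, are morphisms. Take $E'$ and $\W$ dominating $\W_0$, and
 $v'$, $u'$ as in Lemma \ref{lem:fixed}. Put $v=v'|_F$, so that $u'|_F=f_*v$.
 The valuation $v'|_E$ is divisorial over $L$, and $F$ is dense in $E$ with respect to it.
 As $y$ is divisorial, so is $v$.

 Let $z$ be the center of $u'$ on $\W$, and choose $j$ so that the image of $z$ lies in $\Spec A_j$.
 Then $A_j\subset\OO_{\W,z}$, and i) follows from \eqref{eq:retraction}. For $h\in S\cap A_j$, one of $h$ and
 $\varpi^c$ divides the other in $\OO_{\W,z}$. If $\varpi^c$ divides $h$, both sides of ii) equal $c$.
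 Otherwise $h$ is a unit times a monomial in the $t_i$, and $u'(h)=v'(h)$.
\end{proof}

\subsection{Passage to the limit}
Let $I$ be the directed set of pairs $(S,c)$, and choose $(v_i,j_i)$ for each $i\in I$ as in
Proposition \ref{prop:almost}. Fix an ultrafilter on $I$ containing all the sets $\{i\mid i\ge i_0\}$.
The words ``almost all'' refer to this ultrafilter. For almost all $i$, the index $j_i$ takes a single
value $j$. We put $B=B_j$.

The $v_i$ define a valuation $v_\infty$ of $F$ with values in the ultrapower of the ordered group $\R$.
We call a value finite if it lies between two integers. Let $\p\subset B$ be the prime ideal of elements
whose value exceeds all integers. An element of $B_\p$ is a unit if and only if its value is finite.
By Proposition \ref{prop:almost} ii), we have
\begin{equation}\label{eq:invariant}
 v_\infty(f^*h)=v_\infty(h)\qquad\text{for every $h\in B_\p^\times$.}
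\end{equation}

\begin{lem}\label{lem:regular}
 We have $f^*B_\p\subset B_\p$.
\end{lem}

\begin{proof}
 The elements of $F$ whose value is bounded below by an integer form a valuation ring $V$, with center
 $\p$ on $X$. Since $f$ is a morphism, the valuation ring $(f^*)^{-1}(V)$ has center $f(\p)$.
 It contains $B$ by Proposition \ref{prop:almost} i). Hence $f(\p)\in\Spec B$, and $f^*B\subset B_\p$.
 By \eqref{eq:invariant}, $f^*$ maps $B\setminus\p$ to units.
\end{proof}

\begin{prop}\label{prop:data}
 There are a divisorial valuation $v$ of $F$ with $v\ge 0$ on $A_j$, a localization $R_0$ of $B$ at one
 element, an element $H\in R_0$, a tuple $\tau=(\tau_1,\ldots,\tau_r)$ in $R_0$ with $r\ge 0$, and polynomials
 $Q,P_1,\ldots,P_r\in\OO[s,t_1,\ldots,t_r]$ with the following properties:
 \begin{enumerate}
  \item $f^*R_0\subset R_0[1/H]$, and $v(f^*h)\ge v(h)$ for every $h\in R_0$.
  \item $v(H)=v(\tau_1)=\cdots=v(\tau_r)=0$.
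  \item $v(Q(H,\tau))>0$ and $v(Q(0,\tau))=0$.
  \item $v(P_l(\tau_l,f^*\tau))>0$ for each $l$. If $q_l$ denotes the leading coefficient of $P_l$ with
        respect to $s$, then $q_l(f^*\tau)$ is a unit of $R_0[1/H]$ and $v(q_l(f^*\tau))=0$.
 \end{enumerate}
\end{prop}

\begin{proof}
 By Abhyankar's inequality, the value group of $v_\infty$ has finite rational rank, and its residue field
 has finite transcendence degree over $k$. Choose $T_1,\ldots,T_a\in B\setminus\p$ whose values, together
 with $1$, span the same $\Q$-vector space as $v_\infty(B_\p^\times)$. Put $R_0=B[1/(T_1\cdots T_a)]$.
 Then every $h\in R_0\cap B_\p^\times$ has a positive power which is the product of a unit of $R_0$ and an
 element of $R_0$ of value $0$.

 Choose a maximal tuple $\tau$ of elements of $R_0$ of value $0$ whose residues are algebraically independent
 over $k$. Every element of $B_\p$ of value $0$ has a positive power which is a quotient of two elements of
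 $R_0$ of value $0$. Hence its residue is algebraic over $k(\overline{\tau})$.
 By Lemma \ref{lem:regular} and \eqref{eq:invariant}, this applies to the $f^*\tau_l$.
 Their residues are algebraically independent, as we see by applying \eqref{eq:invariant} to polynomials
 in $\tau$ over $\OO$ with non-zero reduction. Therefore each $\overline{\tau}_l$ is algebraic over
 $k(\overline{f^*\tau})$. We lift an equation for it to a polynomial $P_l$ with
 $v_\infty(P_l(\tau_l,f^*\tau))>0$ and $v_\infty(q_l(f^*\tau))=0$.

 Since $R_0$ is a finitely generated $K$-algebra, Lemma \ref{lem:regular} gives $H\in R_0\cap B_\p^\times$
 such that $R_0[1/H]$ contains $f^*R_0$ and all the $q_l(f^*\tau)^{-1}$. Replacing $H$ by a power times a unit
 of $R_0$, we may assume that $v_\infty(H)=0$. The residue of $H$ is non-zero and algebraic over
 $k(\overline{\tau})$, so it satisfies an equation with non-zero constant term. We lift this equation to $Q$.

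 The conditions on values in ii), iii) and iv), and the equalities $v(f^*T_b)=v(T_b)$ for $1\le b\le a$,
 are finite in number and hold for $v_\infty$. Hence they hold for $v=v_i$ for almost all $i$.
 Take such an $i$ with $j_i=j$. The inequality in i) holds on $B$ by Proposition \ref{prop:almost} i),
 and extends to $R_0$ by the equalities for the $T_b$.
\end{proof}

\subsection{An invariant region}
We fix the data of Proposition \ref{prop:data}. Let $\Omega$ be the set of $x\in X^{\an}$ which are dominated
by $v$ on $R_0$ and satisfy $x(Q(0,\tau))=0$. It contains $v$. We also say that $x\in X(C)$ lies in $\Omega$
if its image in $X^{\an}$ does.

\begin{lem}\label{lem:step}
 For $x\in\Omega$, the following hold:
 \begin{enumerate}
  \item $x(H)=0$.
  \item $f(x)$ is dominated by $v$ on $R_0$.
  \item $\overline{\tau}(x)$ is algebraic over $k(\overline{\tau}(f(x)))$.
 \end{enumerate}
\end{lem}

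\begin{proof}
 We have $x(H)\ge 0$, $x(\tau_l)\ge 0$ and $x(Q(H,\tau))>0$. If $x(H)$ were positive, so would be
 $x(Q(0,\tau))$. This proves i), and shows that $x$ is dominated by $v$ on $R_0[1/H]$.
 The morphism $f$ maps $\Spec R_0[1/H]$ into $\Spec R_0$, and $x(f^*h)\ge v(f^*h)\ge v(h)$ for $h\in R_0$.
 This is ii). Finally $x(P_l(\tau_l,f^*\tau))>0$ and $x(q_l(f^*\tau))=0$, which gives iii).
\end{proof}

\begin{lem}\label{lem:orbit-v}
 For every $m\ge 0$, we have $f^m_*v\in\Omega$. The subfields of $\kappa(v)$ generated over $k$ by the
 residues of $f^{m*}\tau$ have the same algebraic closure for all $m$.
\end{lem}

\begin{proof}
 Let $Z_0\subset\mathbb{A}^r_k$ be the subvariety with generic point $\overline{\tau}(v)$. The reduction of
 $Q(0,t)$ does not vanish identically on $Z_0$. We show by induction that $f_*^mv\in\Omega$ and that
 $\overline{\tau}(f_*^mv)$ is a generic point of $Z_0$. Assume this for $m$.
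 By Lemma \ref{lem:step} ii) and iii), $\overline{\tau}(f_*^{m+1}v)$ lies on $Z_0$ and has transcendence
 degree at least $\dim Z_0$. Hence it is generic, and $f_*^{m+1}v\in\Omega$.
 The second assertion follows from Lemma \ref{lem:step} iii) and the equality of transcendence degrees.
\end{proof}

Define rings by $R_{m+1}=R_m[1/f^{m*}H]$. By induction, we have $f^{m*}R_0\subset R_m$ and
$f^*R_m\subset R_{m+1}$. In particular $R_m$ is a localization of $B$.

\begin{lem}\label{lem:dominated}
 If $x,f(x),\ldots,f^m(x)$ lie in $\Omega$, then $x$ is dominated by $v$ on $R_{m+1}$.
\end{lem}

\begin{proof}
 For $0\le i\le m$, Lemmas \ref{lem:step} i) and \ref{lem:orbit-v} give $x(f^{i*}H)=0=v(f^{i*}H)$.
 Thus domination on $R_i$ implies domination on $R_{i+1}$.
\end{proof}

We still have to find a $C$-valued point whose whole orbit lies in $\Omega$. For this we use the following
known lemma (cf.\ \cite[\S 5]{Fakhruddin}, \cite{Amerik}).

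\begin{lem}\label{lem:Amerik}
 Let $Z$ be a variety over $k$, $Z^\circ\subset Z$ a dense open subset, and $\psi\colon Z^\circ\to Z$ a
 dominant morphism. Then there is $z\in Z^\circ(k)$ such that $\psi^m(z)\in Z^\circ$ for every $m\ge 0$.
\end{lem}

\begin{proof}
 Shrinking $Z$ and $Z^\circ$, we may assume that $Z$ is smooth. Spread out the data to
 $\psi\colon\mathcal{Z}^\circ\to\mathcal{Z}$ over a finitely generated subring $\Lambda\subset k$, so that
 $\mathcal{Z}$ is smooth with geometrically irreducible fibers and $\psi$ is dominant on every fiber.
 Let $\mathfrak{m}\subset\Lambda$ be a maximal ideal, with residue field $\F_q$.
 By Hrushovski's theorem (\cite{Hrushovski}, \cite[Theorem 0.1]{Varshavsky}), an irreducible
 self-correspondence of a variety over $\F_q$ with dominant projections meets the graph of every
 sufficiently high power of Frobenius. Hence there is $\overline{z}\in\mathcal{Z}^\circ(\overline{\F}_q)$ such
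 that $\psi(\overline{z})$ is a Frobenius conjugate of $\overline{z}$. The whole orbit of $\overline{z}$ then
 consists of such conjugates, and lies in $\mathcal{Z}^\circ$.

 Take a valuation ring of $k$ dominating $\Lambda_{\mathfrak{m}}$. It is strictly henselian, so $\overline{z}$
 lifts to a point $z$ over it. Each iterate of $z$ lies in $\mathcal{Z}^\circ$, because its reduction does.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
 Put $R=\bigcup_mR_m$. Then i) holds and $f^*R\subset R$. Lemma \ref{lem:dominated} for $x=f_*v$ gives the
 inequality in ii). Let us prove iii).

 The residues of all the $f^{m*}\tau$ generate a subfield of $\kappa(v)$, which is finitely generated over $k$
 because $\kappa(v)$ is. Choose $m$ so that this subfield is generated by the residues of
 \[
  \theta=(\tau,f^*\tau,\ldots,f^{m*}\tau).
 \]
 Let $Z\subset\mathbb{A}_k^{r(m+1)}$ be the subvariety with generic point $\overline{\theta}(v)$.
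 By Lemma \ref{lem:dominated} the point $\overline{\theta}(f_*v)$ lies on $Z$, and by Lemma \ref{lem:orbit-v}
 it is generic. By the choice of $m$, its coordinates are rational functions of $\overline{\theta}(v)$.
 These functions define a dominant rational self-map $\psi$ of $Z$.
 Let $Z^\circ\subset Z$ be the dense open subset on which a fixed common denominator of these functions is
 non-zero, and on which the reduction of $Q(0,t)$ is non-zero at each of the $m+1$ blocks of coordinates.

 Let $\Omega_m$ be the set of $x\in X(C)$ such that $x,f(x),\ldots,f^m(x)$ lie in $\Omega$.
 Such an $x$ is dominated by $v$ on $R_{m+1}$, which contains $\theta$ and $f^*\theta$.
 Hence $\overline{\theta}(x)\in Z(k)$, and
 \begin{equation}\label{eq:psi}
  \overline{\theta}(f(x))=\psi(\overline{\theta}(x))\qquad\text{if $\overline{\theta}(x)\in Z^\circ$.}
 \end{equation}
 If moreover $\psi(\overline{\theta}(x))\in Z^\circ$, then $f(x)\in\Omega_m$. Indeed, $f^{m+1}(x)$ is dominated
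 by $v$ on $R_0$ by Lemma \ref{lem:step} ii), and the last block of \eqref{eq:psi} shows that $Q(0,\tau)$ has
 valuation $0$ at this point.

 Next we show that the smooth points of $\Omega_m$ have enough residues. Write $\OO_v$ as a localization of a
 normal finitely generated $\OO$-algebra $A'\subset F$. Each $h\in F^\times$ satisfies
 $h^a/\varpi^b\in\OO_v^\times$ for some integers $a\ge 1$ and $b$. Hence, after localizing $A'$, we may assume that
 \begin{itemize}
  \item the special fiber of $\Spec A'$ is irreducible,
  \item $A'[1/\varpi]$ contains $R_{m+1}$, and its spectrum maps into the smooth locus of $X$,
  \item and $Q(0,f^{i*}\tau)$ is a unit of $A'$ for $0\le i\le m$.
 \end{itemize}
 By normality, $A'=A'[1/\varpi]\cap\OO_v$. Considering $h^a/\varpi^b$ again, we see that every $\OO_C$-valued
 point $x$ of $\Spec A'$ satisfies $x(h)\ge v(h)$ for $h\in A'[1/\varpi]$.
 Together with ii), this shows that $x$ gives a smooth point in $\Omega_m$.
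 Every closed point of the special fiber lifts to such an $x$ by flatness, and $\theta$ maps the special
 fiber dominantly to $Z$. Shrinking $Z^\circ$, we may therefore assume that every point of $Z^\circ(k)$ is of
 the form $\overline{\theta}(x)$ for a smooth point $x\in\Omega_m$.

 Take $z$ as in Lemma \ref{lem:Amerik}, and a smooth point $x\in\Omega_m$ with $\overline{\theta}(x)=z$.
 By induction, $f^i(x)\in\Omega_m$ and $\overline{\theta}(f^i(x))=\psi^i(z)$ for every $i\ge 0$.
 By Lemma \ref{lem:dominated}, $x$ is dominated by $v$ on $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
 Take $j$, $R$ and $v$ as in Proposition \ref{prop:key}, and put
 \[
  \Theta=\{x\in X(C)\mid\text{$x$ is dominated by $v$ on $R$}\}.
 \]
 By i), $\Theta$ is contained in $U_j$. By ii), $f(\Theta)\subset\Theta$.
 By iii) and Lemma \ref{lem:open}, $\Theta$ contains a polydisc.
 Since $f$ is an iterate of the original map, the theorem follows.
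\end{proof}

\section{Applications}\label{sec:applications}
\subsection{Expanding periodic points}
For a complex Latt\`es map the repelling periodic points are dense, and for a hyperbolic automorphism of a
complex abelian surface the saddle periodic points are dense. Neither phenomenon occurs in our setting.

\begin{cor}
 Assume that $f$ is admissible. Then the smooth periodic points which have a multiplier of absolute value
 greater than $1$ are not dense in $X(C)$.
\end{cor}

\begin{proof}
 Let $D$ and $\ell$ be as in Theorem \ref{thm:main}. By Cauchy's inequality, the derivatives of the maps
 $f^{\ell m}\colon D\to U_j$ are bounded independently of $m$. Hence the multipliers of every periodic point
 in $D$ have absolute value at most $1$.
\end{proof}

\subsection{Periodic polydiscs over $p$-adic fields}

\begin{thm}\label{thm:polydisc}
 Let $K$ be a finite extension of $\Q_p$, $X$ a smooth projective variety over $K$, and $f$ an admissible
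 endomorphism of $X$. Then there are a polydisc $D$ in $X$, defined over a finite extension of $K$, and an
 integer $m\ge 1$ such that $f^m(D)\subset D$.
\end{thm}

\begin{proof}
 Replace $f$ by an iterate, and let $\Theta\subset U_j$ be the invariant set in the proof of
 Theorem \ref{thm:main}. It is closed in $X(C)$. Indeed, $R$ is obtained by inverting elements of $B_j$, each of
 which has constant valuation on $\Theta$. Hence the elements of $R$ are regular at every limit point
 of $\Theta$, and the inequalities defining $\Theta$ pass to the limit.

 As $\Theta$ contains a polydisc, it contains a point over a finite extension $K_1$ of $K$.
 The non-empty compact invariant set $\Theta\cap X(K_1)$ contains a recurrent point $x$, by Birkhoff's
 recurrence theorem. By Lemma \ref{lem:open}, $\Theta$ contains a polydisc around $x$, and the iterates of $f$
 are uniformly Lipschitz on it.

 Choose analytic coordinates over $K_1$ centered at $x$, valid on the ball of radius $\varepsilon_0$.
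 There is $0<\varepsilon\le\varepsilon_0$ such that, whenever $f^m(x)$ lies in the ball of radius $\varepsilon$,
 the map $f^m$ sends this ball into the ball of radius $\varepsilon_0$. It is then given by power series over
 $K_1$ whose coefficients of degree $d$ have absolute value at most $\varepsilon_0\varepsilon^{-d}$.

 Take positive integers $m_i$ with $f^{m_i}(x)\to x$. Since $K_1$ is locally compact, we may assume that the
 Jacobian matrices $M_i$ of $f^{m_i}$ at $x$ converge to a matrix $M$. Fix $a\ge 1$. By the uniform bound on
 the coefficients, $f^{am_i}(x)$ converges to $x$, and the Jacobian matrix of $f^{am_i}$ at $x$ converges
 to $M^a$. Therefore $\lVert M^a\rVert\le\varepsilon_0/\varepsilon$ for all $a$, and $M$ maps some lattice in
 $K_1^N$ into itself. After a linear change of coordinates, we may assume that $M$ has integral entries.
 Then so does $M_i$ for large $i$.

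 For a sufficiently small radius in $|K_1^\times|$, independent of $i$, the terms of degree at least $2$ of
 $f^{m_i}$ map the closed ball $D$ of this radius into itself. For large $i$, the linear term also maps $D$ into
 itself, and the constant term lies in $D$. Hence $f^{m_i}(D)\subset D$.
\end{proof}

\end{document}
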